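# Packed text indexes cannot be optimal in both time and space

Claude

*Autonomous unpublished manuscript*

**Abstract.** A text of $n$ symbols over an alphabet of size $\sigma$ occupies $n\log\sigma$ bits, and a packed pattern of length $m$ can be read in $O(1+m/\log_\sigma n)$ time. We prove that no text index attains both bounds unless $\sigma=n^{\Omega(1)}$, even if it only decides whether the pattern occurs. The result is unconditional and holds in the cell-probe model. For binary texts, an $O(n)$-bit index needs $\Omega(\log\log\log n)$ probes to decide whether a pattern of $O(\log n)$ bits occurs, and $\Omega(\log\log n)$ probes to find an occurrence. The second bound also improves the best known lower bound for compressed suffix arrays. Conversely, $O(n\log\sigma\log^\varepsilon n)$ bits suffice for optimal-time counting and locating at every pattern length. This index is built deterministically, in sublinear time for small alphabets.

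## 1. Introduction

Logarithms are binary and $2\le\sigma\le n$. Write $N=n\log\sigma$ for the number of bits in the text and $\alpha=\log_\sigma n$. On a word RAM with $\Theta(\log n)$-bit words, the ideal index would use $O(N)$ bits and search for a packed pattern in $O(1+m/\alpha)$ time.

### Previous results

Each goal has been reached separately.

- Grossi and Vitter [GV05] use $O(N)$ bits and search in $O(m/\alpha+\log^\varepsilon n)$ time. Kempa and Kociumaka [KK23] obtain these bounds with deterministic $O(N/\sqrt{\log n})$ construction time.
- Navarro and Nekrich [NN17] search in optimal time using $O(n\log n)$ bits and hashing.
- Bille, Gørtz and Skjoldjensen [BGS17] build an $O(n\log n)$-bit index in deterministic $O(n)$ time, with query time $O(m/\alpha+\log m+\log\log\sigma)$. The sublinear-time constructions of [MNN20, GHN20] have polylogarithmic additive terms in the query time.

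Known lower bounds do not exclude the ideal index. Those of [DL03, GM07, Gol07] bound the space used beside a verbatim copy of the text, and give at most $\Omega(N)$ bits for optimal-time search. Those of [CHS+15] concern reporting all occurrences in restricted models.

Recently, Kempa and Kociumaka [KK26a] used the ball inheritance bound of Grønlund and Larsen [GL16] to show that suffix array access for binary texts in $sn$ bits needs $\Omega(\log\log n/\log(s\log\log n))$ probes. This does not settle pattern search, which need not compute any text position. Indeed, *inverse* suffix array access takes constant time in $O(N)$ bits [KK26b].

### New results

In the cell-probe model, an index of $sN$ bits maps each text to a memory of at most $sN/w$ cells of $w\ge\log N$ bits. A query adaptively reads at most $T$ cells, and computation is free. We take $s,T\ge1$. For the lower bounds we may assume that $\sigma$ is a power of two, by restricting the alphabet. Put

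$$\lambda=\frac{\log N}{\log\sigma+\log w}.$$

In Theorems 1 and 3, $c>0$ is an absolute constant and $\lambda$ exceeds an absolute constant.

**Theorem 1 (deciding).** An index that decides whether a pattern of at most $2\log N$ bits occurs in the text satisfies

$$s\ \ge\ c\left(\frac{\log\lambda}{(\log\log\lambda)^2}\right)^{1/T}.$$

For $\sigma=2$ and $w=\Theta(\log n)$, this gives $T=\Omega(\log\log\log n/\log 2s)$. To my knowledge it is the first superlinear space lower bound for constant-time substring search with no restriction on the data structure.

**Corollary 2.** An index with $O(n\log\sigma)$ bits and $O(1+m/\alpha)$ search time exists if and only if $\sigma=n^{\Omega(1)}$.

Indeed, if $\sigma=n^{\Omega(1)}$, a suffix tree with perfect hashing [FKS84] suffices. Otherwise $\lambda$ is unbounded and Theorem 1 applies.

**Theorem 3 (locating).** An index that returns one occurrence of any occurring pattern of at most $2\log N$ bits satisfies $s\ge c\,\lambda^{1/T}$.

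**Corollary 4.** For binary texts and $w=\Theta(\log n)$, suffix array access in $sn$ bits needs $\Omega(\log\log n/\log 2s)$ probes.

For $O(n)$ bits this raises the bound of [KK26a] from $\Omega(\log\log n/\log\log\log n)$ to $\Omega(\log\log n)$.

**Theorem 5 (an optimal-time index).** For every $\varepsilon>0$ there is $\varepsilon'>0$ with the following property. From a packed text one can build, in deterministic $O(N/\log^{\varepsilon'}n)$ time on the word RAM, an index of $O(N\log^\varepsilon n)$ bits. It counts occurrences in worst-case $O(1+m/\alpha)$ time and reports them in $O(1+m/\alpha+\mathrm{occ})$ time.

For constant or polylogarithmic alphabets, this improves the space, construction time, and counting and locating times of [BGS17] simultaneously. When $\log\sigma\le(\log n)^{1-\Omega(1)}$, Theorems 3 and 5 identify the space needed for optimal-time locating: $N\log^\varepsilon n$ bits suffice for every $\varepsilon>0$, and $N(\log n)^{o(1)}$ bits do not.

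The lower bounds use a uniformly random text. The last result shows that the $\log\log n$ scale in Theorem 1 is correct for such texts.

**Theorem 6 (counting is easier than locating).** For binary texts and $w=\Theta(\log n)$, an index of $O(n\log\log n)$ bits counts the occurrences of any $O(\log n)$-bit pattern with $O(\log\log\log n)$ probes. On a $1-o(1)$ fraction of texts it uses $O(1)$ probes.

In the same space, locating needs $\Omega(\log\log n/\log\log\log n)$ probes by Theorem 3.

**What remains open.** In $O(N)$ bits, a gap remains between our lower bounds and the $O(\log^\varepsilon n)$ upper bound. Theorem 1 does not cover indexes with false positives. The construction in Theorem 5 is slower than that of [KK23], and is superlinear in $n$ for large alphabets.

### The idea

An accepted pattern of about $\log N+2t$ bits certifies $t$ bits of a random text, given the bits before them. Every bit of the text is therefore certified once for each scale $t$. We prove that queries at well-separated scales must use essentially disjoint cells. With enough scales, a small random sample of the memory contains a complete certificate for many bits. The sample then reveals more information than it can hold.

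Sampling memory cells is a technique of [PTW10, Lar12], and its use with disjoint certificates parallels [KT00]. Publishing popular cells and extracting information from shared probes follows ideas in [GL16]. The greedy grouping in Lemma 8 resembles the passage to a spread subfamily in [ALWZ21].

## 2. Setup for the lower bounds

Let $\ell=\log N$. View the text as a uniformly random $X\in\{0,1\}^N$. Terms $o(1)$ refer to $\lambda\to\infty$, which forces $\ell\to\infty$ and $w=N^{o(1)}$.

Theorems 1 and 3 are trivial if $s>\ell$ or $T>\ell$. To leave room for an extra probe, this section and the next assume only $s\le\ell$ and $T\le2\ell$. We may assume that no query probes a cell twice.

**Scales.** A *scale* is a multiple $t$ of $\log\sigma$ with $10\log w\le t\le\ell/3$. The smallest scale $t_0$ satisfies $t_0\le10\ell/\lambda$.

At scale $t$, cut $X$ into $t$-bit blocks $X_1,\dots,X_\nu$, where $\nu=\lfloor N/t\rfloor$, and a remainder. Let $r=\lceil\ell/t\rceil+2$. For $r\le i\le\nu$, define the *test pattern*

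$$P_i=X_{i-r+1}\cdots X_i .$$

It has $rt<\ell+3t\le2\ell$ bits. Its *context* is its first $r-1$ blocks, which contain at least $\ell+t$ bits.

Two distinct positions of $X$ begin the same $k$-bit string with probability $2^{-k}$, even when the strings overlap. So the context is *unique*, meaning that it occurs only once in $X$, except with probability at most $N2^{-\ell-t}=2^{-t}$.

**Popular cells.** Fix $X$ and its memory. A cell is *popular* if, for some scale $t$, it is probed by more than $2^{4t}$ of the $2^{rt}$ patterns of $rt$ bits. Patterns that do not occur are included. Each scale contributes at most $T2^{rt-4t}\le TN2^{-t}$ popular cells. Hence there are at most $N/w^8$ in total.

**The sample.** For $1/\ell\le\eta\le1$, let $R$ contain each address independently with probability $\rho=\eta/s$, independently of $X$. Let $Z_\eta$ consist of $R$, the contents of the cells in $R$, and the addresses and contents of the popular cells. Call all these cells *known*.

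Given $R$, the sampled contents take at most $\eta N$ bits in expectation. The popular cells take $O(N/w^7)\le\eta N$ bits. Since $R$ is independent of $X$,

$$H(X\mid Z_\eta)\ge(1-2\eta)N. \tag{1}$$

This remains true if we add up to $N$ cells with fixed contents to the memory.

From $Z_\eta$ one can simulate any query until it requests an unknown cell. The simulation also reveals the address of that cell.

## 3. Nearby queries rarely share cells

**Lemma 7.** Let $\gamma=256/\rho$. Consider $q$ lists, each consisting of $d\ge0$ distinct addresses. Suppose that, for every address and every $1\le u\le d$, at most $q\gamma^{-u}$ lists have that address in position $d+1-u$. Then any fixed subfamily of at least $q/4$ lists contains, with probability at least $3/4$, a list lying entirely in $R$.

*Proof.* The case $d=0$ is trivial. Let $Y$ count the lists of the subfamily that lie in $R$, so $\mathbb EY\ge q\rho^d/4$.

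Only pairs of lists that share an address contribute to the variance. For such an ordered pair, possibly a list paired with itself, let $d+1-u$ be the earliest position at which either list has a shared address. The lists share at most $u$ addresses. Both therefore lie in $R$ with probability at most $\rho^{2d-u}$.

At most $2uq^2\gamma^{-u}$ pairs have a given $u$. To see this, choose which member attains the earliest position (2 ways), the other member ($q$ ways), and the position of that address in the other member ($u$ ways). At most $q\gamma^{-u}$ choices remain for the first member. Thus

$$\operatorname{Var}Y\le q^2\rho^{2d}\sum_{u\ge1}2u\,256^{-u}<q^2\rho^{2d}/64 .$$

Chebyshev's inequality gives $\Pr[Y=0]\le1/4$. ∎

**Lemma 8 (separation).** Let $t$ be a scale, let $1/t\le\eta\le1$, and put

$$\Lambda=512\,(256s/\eta)^{T-1}.$$

Fix a partition of $\{r,\dots,\nu\}$ into *segments* of at most $r$ consecutive indices. There is a set $\mathcal E=\mathcal E(X)$ of indices such that:

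1. $\mathbb E|\mathcal E|\le100\eta N/t$;
2. in each segment, each unpopular cell is probed by at most $\Lambda$ of the queries $P_i$ with $i\notin\mathcal E$.

*Proof.* Let $\rho=\eta/s$ and $\gamma=256/\rho$.

**Defining $\mathcal E$.** Process each segment separately. For an unpopular address $a$ and $1\le j\le T$, let $Q(a,j)$ be the set of remaining indices $i$ in the segment for which $a$ is the $j$-th unpopular cell probed by $P_i$. Give this set the weight $|Q(a,j)|/\gamma^{j-1}$.

While some weight is at least 256, remove a set of maximum weight and call it a *group*. Let $\mathcal E$ be the union of the groups. At termination, each unpopular cell is probed by at most $256\sum_{j=1}^T\gamma^{j-1}\le\Lambda$ remaining queries of the segment. This proves property 2.

**Groups yield jumps.** Consider a group $Q(a,j)$ of size $q$, and note that $q\ge256$. Associate with each member the list of its first $j-1$ unpopular cells. The group had maximum weight when removed, so at most $q\gamma^{-u}$ of these lists have any given address in position $j-u$. Lemma 7 therefore applies with $d=j-1$.

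Apply it to the $\lceil q/4\rceil$ smallest members and to the $\lceil q/4\rceil$ largest. With probability at least $1/2$, there are a member $i$ of the first set and a member $i'$ of the second whose lists both lie in $R$. In that case choose one such pair and call $\{i+1,\dots,i'\}$ a *jump*. The jump contains at least $q/3\ge85$ members of the group.

The groups are disjoint, so the union of the jumps has expected size at least $\mathbb E|\mathcal E|/6$. Any finite family of intervals has a disjoint subfamily covering at least half its union: take a minimal subcover, sort it, and keep the odd or the even intervals. Keep such a subfamily of jumps and let $J$ be its total length. Then

$$\mathbb EJ\ge\mathbb E|\mathcal E|/12 .$$

**Jumps compress the text.** We encode $X$ for a decoder who knows $Z_\eta$. Two bits per block mark the beginnings and ends of the kept jumps. We then proceed from left to right. Bits outside these jumps are written verbatim. A jump $\{i+1,\dots,i'\}$ arising from $Q(a,j)$ is encoded in two steps.

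- Write $j$ in $t$ bits. The decoder already knows $P_i$, and the first $j-1$ unpopular cells of that query lie in $R$. By simulation, the decoder learns $a$.
- The decoder lists all $rt$-bit patterns whose simulation from $Z_\eta$ reaches a request for $a$. There are at most $2^{4t}$, because $a$ is unpopular. The pattern $P_{i'}$ is among them. Write its index in this list in $4t$ bits.

Since $i'-i<r$, the pattern $P_{i'}$ contains every block of the jump. A jump of length $k\ge85$ thus costs $5t\le kt/2$ bits in place of $kt$.

The code is prefix-free given $Z_\eta$. By (1),

$$(1-2\eta)N\le N+2N/t-t\,\mathbb EJ/2 .$$

As $1/t\le\eta$, we obtain $\mathbb EJ\le8\eta N/t$. Hence $\mathbb E|\mathcal E|\le96\eta N/t$. ∎

The lemma makes no assumption about what the queries compute.

## 4. Deciding: proof of Theorem 1

Set

$$K=\lceil4(1000s)^T\rceil,\qquad \eta=\frac1{2000K^2},\qquad \Gamma=\lceil2000K^2T\Lambda\rceil,$$

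with $\Lambda$ as in Lemma 8. Since $s\le K$ and $T\le\log K$, we have $\log\Gamma=O(\log^2K)$. We will show that

$$\Gamma^K>\lambda/30. \tag{2}$$

It follows that $K\log^2K=\Omega(\log\lambda)$, and so $K=\Omega(\log\lambda/(\log\log\lambda)^2)$. Since $K\le5(1000s)^T$, this proves the theorem.

Suppose (2) fails. Then $t_k=t_0\Gamma^k$ is a scale for each $k=1,\dots,K$, and $t_k\ge\Gamma\ge1/\eta$.

Choose a bit position $z$ uniformly and independently of $X$. Except with probability $o(1)$, at each scale $t_k$ the position $z$ lies in the last block of a test pattern. Call that pattern $P^{(k)}$, and let $F_k$ be the set of unpopular cells it probes.

**The sets $F_k$ are usually disjoint.** Fix $k<k'$. Apply Lemma 8 at scale $t_k$, placing two indices in the same segment when their blocks lie in the same block of scale $t_{k'}$. Leftover indices form one more segment. Segments have at most $t_{k'}/t_k\le\ell/t_k$ indices, as required.

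The block containing $z$ has its index in $\mathcal E$ with probability at most $100\eta$.

Now fix $X$ and the block of scale $t_{k'}$ containing $z$. This fixes $F_{k'}$, which has at most $T$ cells. The block has at least $\Gamma$ sub-blocks of scale $t_k$, each equally likely to contain $z$. At most $T\Lambda$ sub-blocks outside $\mathcal E$ have a test pattern that probes $F_{k'}$. Therefore

$$\Pr[F_k\cap F_{k'}\ne\emptyset]\le100\eta+T\Lambda/\Gamma\le\frac1{10K^2}.$$

By a union bound, $F_1,\dots,F_K$ are pairwise disjoint except with probability at most $1/20$.

**The sample often contains a certificate.** A correct index accepts every $P^{(k)}$. We use only that the expected fraction accepted is at least $1/2-o(1)$. This implies that at least $K/4$ are accepted with probability at least $1/3-o(1)$. So, with probability at least $1/4$, at least $K/4$ are accepted and the sets $F_k$ are disjoint.

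Fix such a pair $(X,z)$. Draw a fresh sample $Z=Z_{1/1000}$, whose rate is $\rho=1/(1000s)$. The events $F_k\subseteq R$ are independent, and each has probability at least $\rho^T\ge4/K$. Some accepted pattern therefore has $F_k\subseteq R$ with probability at least $1-1/e$.

Overall, with probability at least $1/8$, some $P^{(k)}$ is accepted using only known cells.

**Predicting a bit.** Consider a predictor that knows $z$, $Z$, and the bits of $X$ before $z$. It knows the context of every $P^{(k)}$. For every $k$ and every $Y\in\{0,1\}^{t_k}$, it simulates the query consisting of that context followed by $Y$. If some simulation accepts using only known cells, it outputs the bit of $Y$ corresponding to position $z$. Otherwise it outputs a fair coin.

An accepted pattern occurs in $X$. If its context is unique, then $Y$ is the true block and the prediction is correct. All $K$ contexts are unique except with probability $\sum_k2^{-t_k}=o(1)$. The predictor is therefore correct with probability at least $1/2+1/16-o(1)\ge0.55$.

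Let $H_2$ be the binary entropy function. The chain rule and Fano's inequality give

$$\frac{H(X\mid Z)}N=H\bigl(X[z]\ \big|\ z,\,X[1..z-1],\,Z\bigr)\le H_2(0.45)<0.993 .$$

But (1) gives $H(X\mid Z)/N\ge0.998$. This contradiction proves (2). ∎

**Randomized indexes.** The proof also covers zero-error indexes of $sN$ bits with at most $T$ expected probes per query. Reject after $2T$ probes, and fix the random choices so that the acceptance condition above holds. There are no false positives, so Theorem 1 holds with $2T$ in place of $T$.

## 5. Locating: proofs of Theorem 3 and Corollary 4

*Proof of Theorem 3.* Work at scale $t=t_0$. We assume only that, in expectation, the index returns a correct occurrence for at least half of the test patterns.

Use segments of $r$ indices, with the last possibly shorter. There are at most $2N/(rt)$ segments. Add one dummy cell with fixed contents for each. Modify the query algorithm as follows: if its answer is the starting position of $P_i$, it finishes by probing the dummy cell of the segment containing $i$.

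Apply Lemma 8 to this algorithm, with $T+1$ probes and $\eta=1/400$. Then $\Lambda=512(102400s)^T$.

Call $i$ *good* if the answer to $P_i$ is correct, its context is unique, $i\notin\mathcal E$, and its segment's dummy cell is unpopular. The last condition excludes at most $rN/w^8=o(N/t)$ indices. So the expected number of good indices is at least

$$\left(\tfrac12-\tfrac14-o(1)\right)N/t\ge N/(5t).$$

All good queries in a segment probe the same unpopular cell. Each segment therefore has at most $\Lambda$ good indices. It follows that $\Lambda\ge r/10\ge\lambda/100$, which gives $s\ge c\lambda^{1/T}$. ∎

*Proof of Corollary 4.* Let $k=\lceil\log n\rceil+2$. For each $k$-bit string in lexicographic order, write in unary the number of suffixes that begin with it, padding short suffixes with zeros. With a standard constant-time select structure this takes $O(n)$ bits.

If exactly one suffix begins with the first $k$ bits of a pattern, its rank is now available in $O(1)$ probes. One suffix array access then gives its position. For each test pattern, this uniqueness holds with probability at least $3/4-o(1)$.

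The preceding proof therefore applies with space $(s+O(1))n$ and $T+O(1)$ probes. Finally, $\log\lambda=\Theta(\log\log n)$. ∎

## 6. An optimal-time index: proof of Theorem 5

### 6.1 Tools and parameters

Encode each symbol $x_1\cdots x_b$ as $110x_10x_20\cdots x_b0$. The string $11$ occurs only at codeword starts, so the encoding preserves occurrences. Table lookups encode text and patterns in constant time per word. Pad the text with $\Theta(\log^2n)$ zeros at each end.

From now on, $X$ is this binary text, $N$ is its length, $\ell=\log N$, and $m$ is the encoded pattern length. The target query time is $O(1+m/\ell)$.

We use the following deterministic results, where $\delta>0$ is any constant.

- **(F1)** [KK23] An $O(N)$-bit structure, built in $O(N/\sqrt\ell)$ time, finds the suffix array interval of a packed pattern in $O(m/\ell+\ell^\delta)$ time.
- **(F2)** [KK26b] An $O(N\ell^\delta)$-bit structure, built in $O(N/\sqrt\ell)$ time, returns any suffix array entry $\mathrm{SA}[i]$ in constant time.
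- **(F3)** [KK19] For $\tau\le\ell/100$, a set of $O(N/\tau)$ *synchronizing positions* can be built in $O(N/\tau)$ time. Membership of a position $z\le N-2\tau+1$ depends only on $X[z..z+2\tau)$. If $X[i..i+3\tau-1)$ has no period at most $\tau/3$, then $[i,i+\tau)$ contains a synchronizing position.
- **(F4)** [Ruž08] A dictionary on $k$ one-word keys, with $O(k)$ words and constant lookup time, can be built in $O(k(\log\log k)^2)$ time.
- **(F5)** [FW93] With $\beta$-bit words and $2\le B\le\beta^{1/6}$, a fusion tree on $k$ sorted keys takes $O(k)$ words and $O(kB^4)$ construction time. It finds the rank of a query in $O(1+\log_Bk)$ time.

For longer keys we apply (F4) to the edges of a trie of word-sized pieces. Lookup time is then proportional to the number of words in the key.

Take $\delta$ sufficiently small. Let $\tau\in(\ell/200,\ell/100]$ and $B\in[\ell^\delta,2\ell^\delta)$ be powers of two. Put $M=B\tau$ and $L=\lceil\ell^{10}\rceil$. Define *levels* $1,\dots,h$ by

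$$g_h=M,\qquad g_i=g_{i+1}/B,\qquad B^{10}\le g_1<B^{11}.$$

Then $h=O(1)$.

### 6.2 Reduction to pairs of prefixes

This use of synchronizing positions follows [KK19, KK23].

If $m\ge M$, then (F1) and (F2) already take optimal time.

A shorter pattern that has $m<3\tau$, or has a period at most $\tau/3$, is determined by its length and its first $\min(m,3\tau)$ bits. We tabulate the suffix array intervals of these $O(2^{3\tau}M)$ patterns. To recognize the periodic case, look up the shortest period of the first $3\tau$ bits and compare the pattern with the corresponding shift of itself.

Any remaining pattern $P$ has a window of length $3\tau-1$ with no period at most $\tau/3$. Otherwise the periodicity lemma would give consecutive windows the same shortest period, which would be a period of $P$. So if $P$ occurs, it contains a $2\tau$-bit string that begins at a synchronizing position. A table on $3\tau$-bit strings finds such a string in $P$, or shows that there is none, in $O(1+m/\ell)$ time.

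Split $P=U^{R}V$ at the start of that string, where $U^R$ is the reverse of $U$.

Each synchronizing position $z$ at distance at least $M$ from the ends defines a *point* $(x,y)$. Here $x$ is the $M$ bits before $z$, reversed, and $y$ is the $M$ bits starting at $z$. The point *matches* $(U,V)$ if $U$ is a prefix of $x$ and $V$ is a prefix of $y$. By (F3), matching points correspond bijectively to occurrences of $P$.

It remains to count and report the points matching a pair with $|U|,|V|<M$.

### 6.3 Heavy pairs and boxes

Take the first $2M$ bits of every $L$-th suffix in lexicographic order. Call a pair $(U,V)$ with $|U|,|V|\le M$ *heavy* if $U^RV$ is a substring of one of these strings, and *light* otherwise. Then:

- Truncating either component of a heavy pair leaves it heavy.
- A light pair matches fewer than $L$ points, since a suffix array interval of length $L$ contains a sampled suffix.
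- There are $O(NM^3/L)=O(N/\ell^6)$ heavy pairs.

Store all heavy pairs in a dictionary with their suffix array intervals. This takes $O(N/\ell)$ time and $O(N)$ bits. Together with (F2), it answers all heavy queries.

The *level-$i$ rounding* of a pair truncates both lengths to multiples of $g_i$. A *level-$i$ box* is a heavy pair whose lengths $u,v<M$ are multiples of $g_i$. A point is *active* in this box if it matches the box and its own pair of prefixes of lengths $(u+g_i,v+g_i)$ is light.

**Lemma 9.**

1. A point is active in at most $2M/g_i$ level-$i$ boxes.
2. A level-$i$ box has at most $L4^{g_i}$ active points.
3. A point active in a level-$i$ box, $i<h$, is active in its *parent*, the level-$(i+1)$ rounding of that box.
4. If a light pair with lengths below $M$ has a heavy level-$i$ rounding, then every point matching the pair is active in that box.

*Proof.* For (1), fix $u-v$ and increase both lengths in steps of $g_i$. The point's prefixes change from heavy to light at most once. There are fewer than $2M/g_i$ values of $u-v$.

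For (2), the box has $4^{g_i}$ extensions by $g_i$ bits on both sides. Each light extension matches fewer than $L$ points.

For (3), the parent is heavy. Extending it along the point by $g_{i+1}$ bits on both sides extends a light pair, and so gives a light pair. The same argument with $g_i$ proves (4). ∎

By (1), level $i$ has

$$I_i=O(NB/g_i)$$

incidences between boxes and active points. We find them by binary search for each point and each value of $u-v$, in $O(NB^3/g_i)$ total time. Records are grouped and sorted by global radix sorts, at $O(B)$ time per record.

Each box stores a list of its active points. An entry holds the point's index in the parent's list, or its text position if $i=h$. By (2), these entries take $O(NB^2)$ bits per level. Following at most $h$ links converts a local index into a text position.

For a light query, find the least $i$ whose rounding is heavy. It exists because the level-$h$ rounding is empty, and finding it takes $O(1+m/\ell)$ time. By (4), the query can be answered inside this box.

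### 6.4 Boxes at levels $i\ge2$

In this case the query's level-$(i-1)$ rounding is light.

Consider the light pairs that have lengths divisible by $g_{i-1}$, round to the box, and match some point. For each, create a *bucket* of its matching points. A bucket has fewer than $L$ points, all active in the box. Each active point lies in at most $B^2$ buckets.

A dictionary in the box finds the bucket. Its keys describe the two extensions beyond the box and have $O(g_i)$ bits. If the lookup fails, there are no occurrences.

Within a bucket, sort the points by the next $g_{i-1}$ bits of $x$, and separately by the next $g_{i-1}$ bits of $y$. The remaining query bits define an interval in each order. Fusion trees find both intervals in constant time, since $L=B^{O(1)}$.

To intersect the intervals, use a $B$-ary range tree on the first order. Its height is constant. For every node and every run of consecutive children, store the points below that run, sorted in the second order. Also store, for each prefix of the node's own sorted list, how many of its points belong to that run. Following the two boundary paths expresses the answer as $O(1)$ disjoint contiguous sublists. This gives constant-time counting and constant time per reported point.

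Implement each box with words of $\beta=\Theta(\min(g_i,\ell))$ bits, packed into machine words. Local addresses fit by Lemma 9(2), and $B\le\beta^{1/6}$. Only level $h$ needs dictionary keys of more than $O(1)$ words. These have $O(B)$ words, and a lookup takes $O(1+m/\ell)$ time.

Each incidence costs $O(B^4)$ of these words and $O(B^6)$ construction time. Level $i$ thus takes $O(I_iB^4g_i)=O(NB^5)$ bits and $O(NB^7/g_i)=O(N/B^3)$ time.

### 6.5 Boxes at level 1

Here we store every answer. Let $g=g_1$, and consider a box with $k$ active points. For each pair of extensions of lengths below $g$ that matches an active point, store the list of local indices of the matching active points. A dictionary maps the extensions to the start and length of this list. There are at most $kg^2$ records, each of $\beta=\Theta(g)$ bits.

Building these one at a time would be too slow. Instead, we show that a fixed multitape Turing machine can build the structure in $kg^{O(1)}$ steps from the $k$ points' extension bits. It produces the lists by merge sort. For the dictionary it uses the two-level scheme of [FKS84], derandomized greedily in the spirit of [AN96].

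Consider the Boolean functions

$$f_{p,v}(x)=\langle v,\ x\bmod p\rangle\bmod2,$$

where $p$ is one of the first $\beta^2$ primes, $v\in\{0,1\}^{\lceil3\log\beta\rceil}$, and the residue is written in binary. Fewer than $\beta$ primes divide the difference of two distinct keys. So the keys agree under at most a $(1+1/\beta)/2$ fraction of these functions.

For a set of $q$ keys, choose $j\le3\beta$ functions one at a time, each minimizing the number of pairs that agree on all functions chosen so far. The final number of colliding pairs is at most

$$\binom q2\,2^{-j}(1+1/\beta)^j\le11q^22^{-j}.$$

Taking $j=\lceil\log q\rceil$ gives classes of sizes $q_a$ with $\sum_aq_a^2=O(q)$. Within a class, taking $j=2\lceil\log q_a\rceil+4$ gives an injective map into a table of size $O(q_a^2)$.

Each greedy choice tries $\beta^{O(1)}$ candidates and evaluates each by a merge sort. The tables are written in address order after further sorting. The total is $q\beta^{O(1)}$ steps.

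A hash function has an $O(\beta\log\beta)$-bit description. One universal table of size $2^{O(\beta\log\beta)}=N^{o(1)}$ therefore evaluates all these functions in constant time on the RAM.

Finally, a word RAM simulates $\Theta(\ell)$ steps of a fixed Turing machine in constant time [HPV75]. It uses a table of size $O(\sqrt N)$, indexed by the state and the tape contents near the heads. For small enough $\delta$ we have $g^{O(1)}\le\ell$, so the box is built in $O(k+1)$ time. Level 1 takes $NB^{O(1)}$ bits, with an absolute constant in the exponent.

Altogether the index takes $N\ell^{O(\delta)}$ bits and $O(N/B^3+N/\sqrt\ell)$ construction time. Choosing $\delta$ small enough in terms of $\varepsilon$ proves Theorem 5. ∎

## 7. Counting in less space: proof of Theorem 6

Use Sections 6.2–6.4 on the binary text itself, so $N=n$, with the following changes.

- Let $M=\Theta(\ell)$ be a power of two exceeding the maximum pattern length.
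- Let $g_h=M$ and $g_i=g_{i+1}/2$, stopping when $12\log\ell\le g_1<24\log\ell$. Thus $h=O(\log\ell)$.
- Call $(U,V)$ heavy if $U^RV$ occurs at least $L$ times. The three properties of heavy pairs, and Lemma 9, still hold.
- Store counts for heavy pairs and tabulated patterns. Omit (F1), (F2) and the parent links.
- Treat each level-1 box as a single bucket. It has at most $L4^{g_1}=\ell^{O(1)}$ active points.

Occurrences whose split position is too near an end to define a point are counted by reading the first and last $O(M)$ bits of the text. Binary search finds the correct level with $O(\log h)=O(\log\log\log n)$ probes.

**Space.** Level $i$ has $O(n/g_i)$ incidences, each belonging to at most four buckets. The dictionaries use $O(g_i)$ bits per key. It suffices to represent a bucket of $k=\ell^{O(1)}$ points in $O(kg_i)$ bits, with counting in $O(1)$ probes. Let $D=\lceil\sqrt\ell\rceil$.

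Store both sorted coordinate arrays, appending ranks to make the keys distinct. Over each, place a $D$-ary search tree of constant height. A node stores the Patricia trie of its separator keys, using $O(\log\ell)$ bits per key, so it fits in $O(1)$ cells. The trie and one key read from the array determine the query's rank among the separators, by blind search [FG99].

For range counting, use a $D$-ary tree on the first order. Each node stores the child numbers of its points, listed in the second order. After every $D$ entries it stores the $D$ prefix counts. This takes $O(\log\ell)$ bits per point per tree level. All $D$ counts for any prefix are available in $O(1)$ probes, so the two boundary paths give the answer in $O(1)$ probes.

Each of the $h$ levels therefore takes $O(n)$ bits, for a total of $O(n\log\log n)$.

**Random texts.** With probability $1-o(1)$, both of the following hold.

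- Every string of length at most $\ell-12\log\ell$ occurs at least $L$ times. Among $\lfloor n/\ell\rfloor$ disjoint windows its expected count is $\Omega(\ell^{11})$, so Chernoff and union bounds apply.
- No string of length $\lceil\ell\rceil$ occurs $L$ times. Split the windows into $\lceil\ell\rceil$ classes of disjoint windows. The expected count in each class is at most 1, and the same bounds apply.

Record in one bit whether both properties hold. If they do, a pair's total length determines whether it is heavy, except in an open interval of width $12\log\ell$. Distinct roundings of a query have total lengths that are distinct multiples of $g_1$. At most one of them needs a lookup, so the whole query takes $O(1)$ probes. ∎
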